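\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[american]{babel}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The ball maximizes the inf-sup constant of the divergence and all partial sums of Cosserat eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how the spectrum of the Cosserat operator $\dv\Delta^{-1}\nabla$, the pressure Schur complement of the Stokes system, depends on the domain. Its lowest point is the square of the inf-sup constant of the divergence. We show that among all bounded domains in $\R^d$ this constant is largest for the ball and only for the ball, and we estimate the deficit by the square of the Fraenkel asymmetry. We then show that for every $k$ the ball also maximizes the sum of the first $k$ Cosserat eigenvalues. No regularity of the boundary is required.
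\end{abstract}

\section{Introduction}\label{sec:intro}

Let $d\ge2$ and let $\Omega\subset\R^d$ be a bounded domain, with no assumption on its boundary. We write $\|\cdot\|$ for the $L^2(\Omega)$ norm and $L^2_0(\Omega)$ for the space of square integrable functions with mean zero. The inf-sup constant of the divergence, also called the LBB constant, is
\begin{equation}\label{eq:beta}
\beta(\Omega)=\inf_{0\ne q\in L^2_0(\Omega)}\ \sup_{0\ne v\in H^1_0(\Omega)^d}\frac{\int_\Omega q\,\dv v}{\|q\|\,\|\nabla v\|}\,.
\end{equation}
It controls the pressure in the Stokes problem. The number $\beta^{-2}\in[1,\infty]$ is the Babu\v ska--Aziz constant \cite{BA}, that is, the best $C$ for which $\dv v=q$ can be solved in $H^1_0(\Omega)^d$ with $\|\nabla v\|^2\le C\|q\|^2$ for all $q\in L^2_0(\Omega)$.

For $q\in L^2(\Omega)$ let $w=w_q$ be the weak solution of
\begin{equation}\label{eq:w}
\left\{
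\begin{aligned}
\Delta w&=\nabla q&&\text{in }\Omega,\\
w&=0&&\text{on }\partial\Omega,
\end{aligned}
\right.
\end{equation}
and set $Sq=\dv w_q$. The Cosserat operator $S$ is self-adjoint, satisfies $0\le S\le 1$, and vanishes on constants. Its min-max values on $L^2_0(\Omega)$ are
\begin{equation}\label{eq:minmax}
\sigma_k(\Omega)=\inf_{\substack{Y\subset L^2_0(\Omega)\\ \dim Y=k}}\ \max_{0\ne q\in Y}\frac{\int_\Omega q\,Sq}{\int_\Omega q^2}\,,\qquad k\ge1 .
\end{equation}
We call them the Cosserat eigenvalues, although for rough domains they may equal the bottom of the essential spectrum. They are invariant under similarities, and $\sigma_1=\beta^2$.

We want to find the domain for which these numbers are largest. The natural candidate is the unit ball $B$, whose spectrum goes back to \cite{Cos}; see also \cite{Mik,CCDL}. Let $\cH_l$ be the space of homogeneous harmonic polynomials of degree $l$.

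\begin{theorem}\emph{[E. and F. Cosserat]}\label{th:ball}
The sequence $\sigma_k(B)$ consists of the numbers
\begin{equation}\label{eq:ball}
\frac{l}{2l+d-2}\,,\quad l\ge1,\qquad\text{with multiplicities}\quad \dim\cH_l=\frac{2l+d-2}{l}\binom{l+d-3}{d-2}.
\end{equation}
In particular $\beta(B)^2=1/d$.
\end{theorem}

For general domains the following upper bounds are known. The first is in \cite{Mik,Cro}. The second follows from the equivalence with the inequality of Friedrichs \cite{Fri}, proved in \cite{HP} and, without regularity assumptions, in \cite{CD}.

\begin{theorem}\emph{[Mikhlin; Horgan--Payne, Costabel--Dauge]}\label{th:half}
If $\partial\Omega$ is smooth, the essential spectrum of $S$ is $\{1/2,1\}$, and hence $\beta(\Omega)^2\le1/2$. If $d=2$, then $\beta(\Omega)^2\le1/2$ for every bounded domain.
\end{theorem}

So the disk is optimal in the plane. For $d\ge3$ these results leave a gap between $1/d$ and $1/2$. We know the question of whether the ball is still optimal from lectures of Costabel and Dauge, and we are not aware of an answer in the literature. To state ours, recall the Fraenkel asymmetry
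\[
\cA(\Omega)=\min\Big\{\frac{|\Omega\,\triangle\, B'|}{|\Omega|}\ :\ B'\text{ a ball},\ |B'|=|\Omega|\Big\}.
\]
We say that $\Omega$ is \emph{essentially} a ball, or an ellipsoid, if it is obtained from one by removing a set of zero $H^1$-capacity. Such a removal changes neither $L^2$ nor $H^1_0$, and therefore does not change $S$.

\begin{theorem}\emph{[Main Result]}\label{th:main}
For every bounded domain $\Omega\subset\R^d$,
\[
\beta(\Omega)^2\le\frac1d\,,
\]
with equality if and only if $\Omega$ is essentially a ball. Moreover,
\begin{equation}\label{eq:stab}
\beta(\Omega)^{-2}\ge d+\frac{d+2}{2d}\,\cA(\Omega)^2 ,
\end{equation}
and for $d\ge3$ the exponent $2$ of $\cA$ cannot be lowered, whatever positive constant is put in front of it.
\end{theorem}

The inequality in Theorem \ref{th:main} is elementary, and we give two short proofs of it. One of them extends to the whole sequence \eqref{eq:minmax}. Set
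\[
N_0=0,\qquad N_n=\dim\cH_1+\dots+\dim\cH_n ,
\]
so that $N_1=d$, and $N_n=n(n+2)$ when $d=3$.

\begin{theorem}\emph{[Sums of Higher Eigenvalues]}\label{th:sums}
For every bounded domain $\Omega\subset\R^d$ and every $k\ge1$,
\begin{equation}\label{eq:sums}
\sigma_1(\Omega)+\dots+\sigma_k(\Omega)\le\sigma_1(B)+\dots+\sigma_k(B).
\end{equation}
For $k=N_n$ the right-hand side equals $\binom{n+d-2}{d-1}$. If $k<d$, equality holds if and only if $\Omega$ is essentially a ball. If $k=d$, equality implies that $\Omega$ is essentially an ellipsoid. If $d\ge3$ and $k=N_n$, equality holds for all ellipsoids sufficiently close to $B$.
\end{theorem}

In dimension three, for example, the first $3$ eigenvalues of any domain add up to at most $1$, the first $8$ to at most $3$, and the first $15$ to at most $6$. We do not classify all the cases of equality for $k>d$.

The idea of the proof is the following. On functions with values in a Clifford module, the quadratic form of $S$ is that of an orthogonal projection whose kernel is the kernel of the Dirac operator. The trace of $S$ on the harmonic polynomials of degree at most $n$ is therefore bounded by the rank of the Dirac operator on this space. This rank does not depend on $\Omega$, and it gives exactly the value for the ball.

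Section \ref{sec:not} fixes the notation and introduces the projection. The trace estimate is proved in Section \ref{sec:upper}. Section \ref{sec:lower} contains the proof of \eqref{eq:stab} and completes the proof of Theorem \ref{th:main}. In Section \ref{sec:high} we prove Theorem \ref{th:sums} and derive some consequences.

There is a large literature on $\beta(\Omega)$. It is positive on John domains \cite{ADM}. Its dependence on the domain and its approximation are studied in \cite{BCDG}, the effect of corners in \cite{CCDL}, and the three-dimensional analogue of the Friedrichs inequality in \cite{Vel}. Explicit test pressures were used in \cite{CO,Dob} to show that $\beta$ degenerates on elongated domains. The orthogonal decomposition in Lemma \ref{lem:proj} is a standard tool of Clifford analysis \cite{GS}, and so is the dimension count in Theorem \ref{th:trace} \cite{DSS}. The fact that ellipsoids preserve the sum over each cluster of eigenvalues has a counterpart for the Neumann--Poincar\'e operator \cite{Rit}. For the Neumann Laplacian, a sharp inequality involving the whole first cluster of the ball was obtained only recently \cite{HLT}, whereas \eqref{eq:sums} covers all clusters.

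\section{Notation, auxiliary spaces and operators}\label{sec:not}

The weak form of \eqref{eq:w} is
\[
\int_\Omega\nabla w_q:\nabla v=\int_\Omega q\,\dv v\qquad\text{for all }v\in H^1_0(\Omega)^d .
\]
It shows that
\begin{equation}\label{eq:form}
\int_\Omega q\,Sq=\|\nabla w_q\|^2=\sup_{0\ne v\in H^1_0(\Omega)^d}\frac{\big(\int_\Omega q\,\dv v\big)^2}{\|\nabla v\|^2}\,.
\end{equation}
For a finite dimensional space $X\subset L^2(\Omega)$ with orthonormal basis $(q_i)$ we put
\[
\tr_XS=\sum_i\int_\Omega q_i\,Sq_i .
\]
Let $X_n=\cH_0\oplus\dots\oplus\cH_n$, regarded as a subspace of $L^2(\Omega)$. The space $Y_n=X_n\cap L^2_0(\Omega)$ has dimension $N_n$, and $\tr_{X_n}S=\tr_{Y_n}S$ because $S1=0$. By \eqref{eq:minmax}, the $j$-th eigenvalue of the compression of $S$ to $Y_n$ is at least $\sigma_j(\Omega)$. Hence
\begin{equation}\label{eq:ritz}
\sigma_1(\Omega)+\dots+\sigma_{N_n}(\Omega)\le\tr_{X_n}S .
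\end{equation}

Let $u\in H^1_0(\Omega)$ be the torsion function, $-\Delta u=1$, which is positive in $\Omega$. Let $T(\Omega)=\int_\Omega u=\|\nabla u\|^2$. For the coordinate functions we have
\begin{equation}\label{eq:lin}
w_{x_j}=-u\,{\bf e}_j,\qquad \int_\Omega x_j\,Sx_j=T(\Omega).
\end{equation}

\begin{remark}\label{rem:ball}
We recall why Theorem \ref{th:ball} holds. If $\Omega=B$ and $h\in\cH_l$, $l\ge1$, then
\[
w_h=\frac{(|x|^2-1)\nabla h}{2(2l+d-2)}\,,\qquad Sh=\frac{l}{2l+d-2}\,h .
\]
Harmonic polynomials are dense among the harmonic functions of $L^2(B)$. The orthogonal complement of the latter is the closure of $\Delta C_c^\infty(B)$, and $S$ is the identity there, since $w_{\Delta\varphi}=\nabla\varphi$. By \eqref{eq:ball},
\begin{equation}\label{eq:balltrace}
\sigma_1(B)+\dots+\sigma_{N_n}(B)=\sum_{l=1}^n\binom{l+d-3}{d-2}=\binom{n+d-2}{d-1},
\end{equation}
and this is also the value of $\tr_{X_n}S$ for the ball.
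\end{remark}

Next we introduce the Dirac operator. Let $\Lambda$ be the exterior algebra of $\R^d$, a Euclidean space of dimension $2^d$. Let $E_i:\Lambda\to\Lambda$ be the sum of the exterior and the interior multiplication by ${\bf e}_i$. These maps are symmetric and satisfy
\begin{equation}\label{eq:cliff}
E_iE_j+E_jE_i=2\delta_{ij}I .
\end{equation}
For $a\in\Lambda$ this gives $E_ia\cdot E_ja=\frac12\,a\cdot(E_iE_j+E_jE_i)a=\delta_{ij}|a|^2$. Thus
\begin{equation}\label{eq:ortho}
E_1a,\dots,E_da\quad\text{are orthonormal whenever }|a|=1 .
\end{equation}
The operator $D=\sum_iE_i\partial_i$ acts on $\Lambda$-valued functions. It is formally skew-adjoint and $D^2=\Delta$, so that
\begin{equation}\label{eq:iso}
\|Dv\|=\|\nabla v\|\qquad\text{for all }v\in H^1_0(\Omega;\Lambda).
\end{equation}
Therefore $DH^1_0(\Omega;\Lambda)$ is a closed subspace of $L^2(\Omega;\Lambda)$. We denote by $\Pi$ the orthogonal projection onto it. The next lemma relates $\Pi$ to $S$.

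\begin{lemma}\label{lem:proj}
\begin{enumerate}
\item[(i)] For $f\in L^2(\Omega;\Lambda)$ we have $\Pi f=Dv$, where $v\in H^1_0(\Omega;\Lambda)$ solves $\Delta v=Df$. In particular, $\Pi f=0$ if and only if $Df=0$ in $\Omega$.
\item[(ii)] For $q\in L^2(\Omega)$ and a unit vector $a\in\Lambda$,
\begin{equation}\label{eq:key}
\Pi(qa)=D\Big(\sum_{i=1}^d(w_q)_i\,E_ia\Big)\qquad\text{and}\qquad\|\Pi(qa)\|^2=\int_\Omega q\,Sq .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
A function is orthogonal to $DH^1_0(\Omega;\Lambda)$ exactly when $D$ annihilates it in the sense of distributions. Since $D(f-Dv)=Df-\Delta v=0$, we get (i).

The function $v=\sum_i(w_q)_iE_ia$ belongs to $H^1_0(\Omega;\Lambda)$ and satisfies $\Delta v=\sum_i\partial_iq\,E_ia=D(qa)$. So the first formula in \eqref{eq:key} follows from (i). Using \eqref{eq:iso}, \eqref{eq:ortho} and \eqref{eq:form} in turn, we find
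\[
\|Dv\|^2=\|\nabla v\|^2=\|\nabla w_q\|^2=\int_\Omega q\,Sq .\qedhere
\]
\end{proof}

\section{The upper bound for the traces}\label{sec:upper}

For a space $X$ of scalar functions, $X\otimes\Lambda$ denotes the space of $\Lambda$-valued functions with all components in $X$.

\begin{theorem}\emph{[Upper Bound]}\label{th:trace}
For every bounded domain $\Omega$ and every $n\ge1$,
\begin{equation}\label{eq:trace}
\tr_{X_n}S\le\binom{n+d-2}{d-1}.
\end{equation}
Equality holds if and only if $\Pi$ maps $X_n\otimes\Lambda$ into itself.
\end{theorem}

\begin{proof}
Let $Z=X_n\otimes\Lambda$ and $Z_0=\{f\in Z: Df=0\}$, and let $Z_1$ be the orthogonal complement of $Z_0$ in $Z$ with respect to $L^2(\Omega;\Lambda)$. The number
\[
r=\dim Z_1=\dim D(Z)
\]
is the rank of $D$ on a fixed space of polynomials, so it does not depend on $\Omega$.

We compute the Hilbert--Schmidt norm of $\Pi|_Z$ in two orthonormal bases of $Z$. The first is $(q_ia_\alpha)$, where $(q_i)$ and $(a_\alpha)$ are orthonormal bases of $X_n$ and $\Lambda$. The second is a basis of $Z_0$ followed by a basis $f_1,\dots,f_r$ of $Z_1$. By Lemma \ref{lem:proj},
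\begin{equation}\label{eq:HS}
2^d\,\tr_{X_n}S=\sum_{i,\alpha}\|\Pi(q_ia_\alpha)\|^2=\sum_{j=1}^r\|\Pi f_j\|^2\le r .
\end{equation}
Equality holds in \eqref{eq:HS} exactly when $\Pi$ is the identity on $Z_1$. In that case $\Pi Z=Z_1\subset Z$. Conversely, if $\Pi Z\subset Z$, then $\Pi|_Z$ is an orthogonal projection of $Z$ with kernel $Z_0$, so it is the identity on $Z_1$.

It remains to find $r$. If $f\in Z$, then $m=Df$ is a polynomial of degree at most $n-1$, and $Dm=\Delta f=0$. By \eqref{eq:cliff}, the last equation can be written as
\[
\partial_dm=-E_d\sum_{i<d}E_i\,\partial_im .
\]
Hence all the derivatives of $m$ on the hyperplane $\{x_d=0\}$ are determined by the restriction of $m$ to this hyperplane, and so is $m$ itself. The restriction is a $\Lambda$-valued polynomial of degree at most $n-1$ in $d-1$ variables. Therefore
\[
r\le2^d\binom{n+d-2}{d-1}.
\]
The opposite inequality follows by applying \eqref{eq:HS} to the ball and using \eqref{eq:balltrace}. So $r=2^d\binom{n+d-2}{d-1}$, and both assertions follow from \eqref{eq:HS}.
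\end{proof}

Taking $n=1$ in \eqref{eq:ritz} and \eqref{eq:trace}, we already obtain
\begin{equation}\label{eq:first}
d\,\beta(\Omega)^2\le\sigma_1(\Omega)+\dots+\sigma_d(\Omega)\le\tr_{X_1}S\le1 .
\end{equation}

\section{The lower bound for the Babu\v ska--Aziz constant}\label{sec:lower}

In this section we prove the quantitative part of Theorem \ref{th:main}.

\begin{theorem}\emph{[Lower Bound]}\label{th:lower}
Every bounded domain satisfies \eqref{eq:stab}. If $d\ge3$, there are smooth domains $\Omega_t$, defined for small $|t|$, and constants $c,C>0$ such that
\begin{equation}\label{eq:sharp}
\beta(\Omega_t)^{-2}\le d+Ct^2\qquad\text{and}\qquad\cA(\Omega_t)\ge c|t| .
\end{equation}
\end{theorem}

We begin with three lemmas. The first is a standard estimate for the moment of inertia $I(\Omega)=\int_\Omega|x|^2$.

\begin{lemma}\label{lem:inertia}
If $|\Omega|=|B|$, then
\[
I(\Omega)\ge I(B)\Big(1+\frac{d+2}{2d^2}\,\cA(\Omega)^2\Big).
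\]
\end{lemma}

\begin{proof}
Put $\delta=|\Omega\setminus B|/|B|=|B\setminus\Omega|/|B|$, so that $\cA(\Omega)\le2\delta$, and put $p=1+2/d$. The integral of $|x|^2$ over $\Omega\setminus B$ is at least its integral over the shell $\{1<|x|^d<1+\delta\}$. Its integral over $B\setminus\Omega$ is at most its integral over the shell $\{1-\delta<|x|^d<1\}$. Hence
\[
I(\Omega)-I(B)\ge I(B)\big[(1+\delta)^p+(1-\delta)^p-2\big].
\]
The bracket and its first derivative vanish at $\delta=0$. Its second derivative is at least $2p(p-1)$, because $s\mapsto s^{p-2}$ is convex. So the bracket is at least $p(p-1)\delta^2=2(d+2)\delta^2/d^2$.
\end{proof}

The second lemma deals with equality in \eqref{eq:first}.

\begin{lemma}\label{lem:ell}
If $\tr_{X_1}S=1$, then $\Omega$ is essentially an ellipsoid.
\end{lemma}

\begin{proof}
By Theorem \ref{th:trace}, $\Pi(x_1a)$ is affine for every unit vector $a\in\Lambda$. By \eqref{eq:key} and \eqref{eq:lin},
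\[
\Pi(x_1a)=-\sum_{i=1}^d\partial_iu\;E_i(E_1a).
\]
The vectors $E_i(E_1a)$ are orthonormal, so every $\partial_iu$ is affine. Since $\Omega$ is connected, $u$ coincides in $\Omega$ with a quadratic polynomial $P$.

Let $E$ be the component of $\{P>0\}$ that contains $\Omega$, and extend $u$ by zero to an element of $H^1(\R^d)$. Then $\chi_\Omega=u/P$ belongs to $H^1_{\rm loc}(E)$ and takes only the values $0$ and $1$. Hence $\chi_\Omega=1$ a.e.\ in $E$, and in particular $E$ is bounded. It follows that $P$ has a local maximum in $E$, so it is concave. As $E$ is bounded, the Hessian of $P$ is negative definite and $E$ is an ellipsoid.

Finally, the quasi-continuous representative of $u$ equals $P$ a.e.\ in $E$, and hence quasi everywhere in $E$. It also vanishes quasi everywhere outside $\Omega$, because $u\in H^1_0(\Omega)$; see \cite[Section 3.3]{HPi} for both facts. Since $P>0$ in $E$, the set $E\setminus\Omega$ has zero capacity.
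\end{proof}

The last lemma provides the domains in \eqref{eq:sharp}. Let
\[
g(x)=\sum_{i=1}^dx_i^4,\qquad\Phi_t(x)=(1+t\,g(x))\,x,\qquad\Omega_t=\Phi_t(B).
\]

\begin{lemma}\label{lem:analytic}
If $d\ge3$, the function $t\mapsto\sigma_1(\Omega_t)$ is analytic near $t=0$.
\end{lemma}

\begin{proof}
Put $F_t=\nabla\Phi_t$ and $J_t=\det F_t$. The unitary map $q\mapsto J_t^{1/2}\,q\circ\Phi_t$ from $L^2(\Omega_t)$ to $L^2(B)$ transforms the Cosserat operator of $\Omega_t$ into $S_t=K_tA_t^{-1}K_t^*$. Here $K_t$ and $A_t$ are defined for $v,v'\in H^1_0(B)^d$ by
\[
K_tv=J_t^{1/2}\,\tr(\nabla v\,F_t^{-1}),\qquad
\langle A_tv,v'\rangle=\int_B(\nabla v\,F_t^{-1}):(\nabla v'\,F_t^{-1})\,J_t .
\]
Thus $S_t$ depends analytically on $t$ in the operator norm.

By Remark \ref{rem:ball}, $S_0$ has the simple eigenvalue $0$ and the eigenvalue $1/d$ with eigenspace $\cH_1$. The rest of its spectrum lies in $[2/(d+2),1]$, and $2/(d+2)>1/d$ since $d\ge3$. So for small $|t|$ the spectral projection $P_t$ of $S_t$ for a small interval around $1/d$ has rank $d$ and is analytic in $t$ \cite[Chapter VII]{Kato}. Below this interval $S_t$ has only the simple eigenvalue $0$.

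The group $G$ of signed permutation matrices commutes with $\Phi_t$, hence with $S_t$ and $P_t$. The character of its representation on the range of $P_t$ is continuous in $t$ and can take only finitely many values, so it is constant. This representation is therefore equivalent to the one on $\cH_1$, which is irreducible. The eigenspaces of $S_t$ are $G$-invariant, so $S_t$ has a single eigenvalue on the range of $P_t$. Hence $\sigma_1(\Omega_t)=\frac1d\tr(S_tP_t)$, which is analytic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lower}]
After a similarity we may assume that $|\Omega|=|B|$ and that the centroid of $\Omega$ is the origin. Then $x_j\in L^2_0(\Omega)$, and \eqref{eq:lin} gives $\beta^2\int_\Omega x_j^2\le T(\Omega)$. Summing over $j$ we get
\[
\beta(\Omega)^{-2}\ge\frac{I(\Omega)}{d\,T(\Omega)}\,.
\]
By the Saint-Venant inequality \cite{Pol,Tal}, $T(\Omega)\le T(B)$ for every open set with $|\Omega|=|B|$. Moreover,
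\[
T(B)=\frac{|B|}{d(d+2)}\,,\qquad I(B)=\frac{d\,|B|}{d+2}\,,
\]
so $I(B)=d^2\,T(B)$. Now \eqref{eq:stab} follows from Lemma \ref{lem:inertia}.

Let $d\ge3$. By \eqref{eq:first}, the analytic function of Lemma \ref{lem:analytic} has a maximum at $t=0$. Hence $\sigma_1(\Omega_t)=1/d+O(t^2)$, which is the first estimate in \eqref{eq:sharp}.

For the second estimate, let $B_y$ be the ball of volume $|\Omega_t|$ centered at $y$, and let $R$ be its radius. Since $\Omega_t=-\Omega_t$,
\[
|B_0\,\triangle\, B_y|\le|B_{-y}\,\triangle\, B_y|\le2\,|\Omega_t\,\triangle\, B_y| .
\]
Therefore, for every $y$,
\[
3\,|\Omega_t\,\triangle\, B_y|\ge|\Omega_t\,\triangle\, B_0|=\frac1d\int_{S^{d-1}}\big|(1+t\,g)^d-R^d\big| .
\]
The last integral is at least a positive constant times $|t|$, because $g$ is not constant on the sphere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
The bound $\beta^2\le1/d$ follows from \eqref{eq:first}, and also from \eqref{eq:stab}. Theorem \ref{th:lower} gives \eqref{eq:stab} and the optimality of the exponent.

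Suppose that $\beta(\Omega)^2=1/d$. Then $\tr_{X_1}S=1$ by \eqref{eq:first}, so $\Omega$ is essentially an ellipsoid by Lemma \ref{lem:ell}. By \eqref{eq:stab} we have $\cA(\Omega)=0$, so this ellipsoid is a ball. The converse is contained in Theorem \ref{th:ball}.
\end{proof}

\section{Sums of the higher eigenvalues}\label{sec:high}

Write $s_k(\Omega)=\sigma_1(\Omega)+\dots+\sigma_k(\Omega)$ and $s_0=0$. Since the $\sigma_j$ are nondecreasing, $s_k(\Omega)$ is a convex function of $k$.

\begin{proof}[Proof of Theorem \ref{th:sums}]
By \eqref{eq:ritz}, \eqref{eq:trace} and \eqref{eq:balltrace}, we have $s_{N_n}(\Omega)\le s_{N_n}(B)$ for every $n\ge0$. On each interval $N_{n-1}\le k\le N_n$ the function $s_k(B)$ is affine, while $s_k(\Omega)$ is convex. This proves \eqref{eq:sums} for all $k$.

For $1\le k<d$, convexity and $s_d(\Omega)\le1$ give
\[
s_k(\Omega)\le\frac{d-k}{d-1}\,\sigma_1(\Omega)+\frac{k-1}{d-1}=\frac kd-\frac{d-k}{d-1}\Big(\frac1d-\sigma_1(\Omega)\Big).
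\]
So equality in \eqref{eq:sums} forces $\sigma_1(\Omega)=1/d$, and Theorem \ref{th:main} applies. For $k=d$, equality implies $\tr_{X_1}S=1$ by \eqref{eq:first}, and Lemma \ref{lem:ell} applies.

Now let $\Omega=\{P>0\}$ be an ellipsoid, with $P$ quadratic. The map $p\mapsto\Delta(Pp)$ sends the polynomials of degree at most $n-1$ into themselves. It is injective by the maximum principle, and hence bijective. Thus for $f\in X_n\otimes\Lambda$ the function $v$ of Lemma \ref{lem:proj}(i) is a polynomial of degree at most $n+1$. Then $\Pi f=Dv$ has degree at most $n$, and $\Delta Dv=D^2f=0$. So $\Pi f\in X_n\otimes\Lambda$, and equality holds in \eqref{eq:trace}. The same argument shows that $S$ maps $X_n$, and therefore $Y_n$, into itself.

It remains to see that for $d\ge3$, and $\Omega$ close to $B$, the eigenvalues of $S$ on $Y_n$ are the lowest ones. After a translation, $\Omega=L(B)$ with $L$ linear. Put $\kappa=\|L\|\,\|L^{-1}\|$. The substitutions $q\mapsto q\circ L$ and $v\mapsto L^{-1}v\circ L$ in \eqref{eq:form} change the quotient in \eqref{eq:minmax} by a factor between $\kappa^{-2}$ and $\kappa^2$. Hence, as $L$ tends to the identity,
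\[
\sigma_{N_n+1}(\Omega)\to\frac{n+1}{2n+d}
\qquad\text{and}\qquad
\max_{0\ne q\in Y_n}\frac{\int_\Omega q\,Sq}{\int_\Omega q^2}\to\frac{n}{2n+d-2}\,.
\]
For the second limit we also used that the finite dimensional space $\{q\circ L:q\in Y_n\}$ converges to the corresponding space for the ball.

When $d\ge3$ the second limit is smaller than the first. So for $L$ close to the identity, the $N_n$ eigenvalues of $S$ on $Y_n$ lie below $\sigma_{N_n+1}(\Omega)$. They must then be $\sigma_1(\Omega),\dots,\sigma_{N_n}(\Omega)$, and their sum is $\tr_{X_n}S=s_{N_n}(B)$.
\end{proof}

\begin{remark}
The sums in \eqref{eq:sums} cannot be replaced by individual eigenvalues. If $d\ge3$ and $\Omega$ is an ellipsoid close to $B$ which is not a ball, then $s_d(\Omega)=1$ and $\sigma_1(\Omega)<1/d$. Hence $\sigma_d(\Omega)>\sigma_d(B)$.
\end{remark}

A classical argument from the theory of majorization \cite{MOA} turns \eqref{eq:sums} into a family of further inequalities.

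\begin{corollary}\label{cor:concave}
Let $\Psi:[0,1]\to[-\infty,\infty)$ be concave, nondecreasing and finite on $(0,1]$. Then for every bounded domain $\Omega$ and every $k$,
\[
\sum_{j=1}^k\Psi(\sigma_j(\Omega))\le\sum_{j=1}^k\Psi(\sigma_j(B)).
\]
\end{corollary}

\begin{proof}
For $j\le k$ let $c_j$ be the right derivative of $\Psi$ at $\sigma_j(B)$, and put $c_{k+1}=0$. Then $c_1\ge\dots\ge c_{k+1}$. Concavity and summation by parts give
\[
\sum_{j=1}^k\big[\Psi(\sigma_j(\Omega))-\Psi(\sigma_j(B))\big]\le\sum_{j=1}^kc_j\big[\sigma_j(\Omega)-\sigma_j(B)\big]=\sum_{j=1}^k(c_j-c_{j+1})\big[s_j(\Omega)-s_j(B)\big].
\]
The last sum is nonpositive by \eqref{eq:sums}.
\end{proof}

In particular, for every $k$ the ball maximizes $\sigma_1\cdots\sigma_k$ and minimizes $\sigma_1^{-1}+\dots+\sigma_k^{-1}$. The choice $\Psi(\sigma)=-(\frac12-\sigma)_+^p$ with $p\ge1$ gives, for $d=3$ and $p>2$, the sharp bound
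\[
\sum_{j=1}^\infty\Big(\frac12-\sigma_j(\Omega)\Big)_+^p\ge2^{-p}\Big[(1-2^{1-p})\,\zeta(p-1)-1\Big].
\]
For $p=1$ and any $d\ge3$ the corresponding series for the ball diverges. Hence $\sigma_j(\Omega)<1/2$ for all $j$ and all bounded domains in these dimensions. By Theorem \ref{th:half}, every smooth bounded domain in $\R^d$, $d\ge3$, therefore has infinitely many Cosserat eigenvalues below $1/2$.

\begin{remark}
The bounds pass to conforming discretizations of the Stokes problem. Restricting the supremum in \eqref{eq:form} to a discrete velocity space can only lower it. So if the discrete pressure space contains $Y_n$, the eigenvalues of the discrete Schur complement satisfy \eqref{eq:sums} for $k\le N_n$. In particular, no conforming method whose pressures include the affine functions has an inf-sup constant above $1/\sqrt d$, on any domain.
\end{remark}

\end{document}
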